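\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{question}{\bf Question}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\BB{{\mathcal B}}
\def\HH{{\mathcal H}}
\def\OO{{\mathcal O}}
\def\TT{{\mathcal T}}
\def\VV{{\mathcal V}}
\def\ZZ{{\mathcal Z}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{Degree growth and classification of resonant rational surface maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The dynamical degrees of a dominant rational self-map $f$ of a complex projective surface satisfy $\lambda_2\le\lambda_1^2$. We classify the non-invertible maps for which equality holds. Such a map preserves a fibration, or is birationally conjugate to a holomorphic self-map of a normal projective surface, or is a finite quotient of a monomial map. We deduce that the degrees of the iterates of {\em any} dominant rational surface map grow like $n^\ell\lambda_1^n$ with $\ell\in\{0,1,2\}$, and that $f$ preserves a fibration when $\ell>0$. This proves Silverman's degree growth conjecture in dimension two. In arbitrary dimension, we show that a polynomial factor forces an invariant fibration provided that the map is sufficiently ramified.
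\end{abstract}

\maketitle

\section{Introduction}

Let $f:X\dashrightarrow X$ be a dominant rational self-map of a complex projective manifold of dimension $d$, and fix an ample class $H$. The {\em degrees} and the {\em first dynamical degree} of $f$ are
\[
\deg(f^n):=(f^n)^*H\cdot H^{d-1},\qquad \lambda_1:=\lim_{n\to\infty}\deg(f^n)^{1/n},
\]
and $\lambda_d$ denotes the topological degree. We write $a_n\asymp b_n$ when $a_n/b_n$ is bounded away from $0$ and $\infty$. Up to $\asymp$, the sequence $\deg(f^n)$ depends neither on $H$ nor on the birational model.

If $f$ is algebraically stable, then its iterates act on $H^{1,1}(X;\C)$ by the powers of a single matrix, and the Jordan form gives
\begin{equation}\label{growth}
\deg(f^n)\asymp n^\ell\lambda_1^n\qquad\text{for some integer }\ell\ge0.
\end{equation}
This is the situation that Koch and Roeder \cite{KR} establish for their maps on $\overline{\mathcal M}_{0,n}$. In general a stable model need not exist \cite{Fa}, and $\lambda_1$ can be transcendental \cite{BDJ}. Silverman \cite[Conjecture 2]{Si} conjectured that the exponent is an integer nonetheless: for $X=\P^d$, the infimum of those $\ell\geq 0$ for which $\deg(f^n)=O(n^\ell\lambda_1^n)$ should belong to $\{0,\ldots,d\}$.

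On a surface one always has $\lambda_2\le\lambda_1^2$, and two regimes are understood. If $\lambda_2<\lambda_1^2$, then (\ref{growth}) holds with $\ell=0$ \cite{BFJ}. If $\lambda_2=\lambda_1^2=1$, then $f$ is birational and (\ref{growth}) holds with $\ell\in\{0,1,2\}$; the map preserves a fibration of genus $0$ when $\ell=1$ and of genus $1$ when $\ell=2$ \cite{Gi,DF}. This article treats the remaining maps, those with
\[
\lambda_2=\lambda_1^2>1,
\]
which we call {\em resonant}.

We say that $f$ {\em preserves a fibration} if $\pi\circ f=g\circ\pi$ for some dominant rational map $\pi:X\dashrightarrow B$ with connected fibers and $0<\dim B<d$, and some rational self-map $g$ of $B$. A {\em quotient of a monomial map} is the self-map of $(\C^*)^2/\Delta$ induced by a map $x\mapsto c\,x^A$, where $A$ is an integer matrix and $\Delta$ is a finite group of automorphisms of the variety $(\C^*)^2$. We begin with the classification.

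\begin{theorem}\label{main}
Every resonant map $f:X\dashrightarrow X$ satisfies at least one of the following.
\begin{enumerate}
\item It preserves a fibration by curves of genus $0$ or $1$.
\item It is birationally conjugate to a holomorphic self-map of a normal projective surface.
\item It is birationally conjugate to a quotient of a monomial map whose matrix has eigenvalues $\lambda_1e^{\pm i\pi\omega}$ with $\omega$ irrational.
\end{enumerate}
If $\deg(f^n)/\lambda_1^n$ is unbounded, then {\rm(1)} holds.
\end{theorem}

The monomial maps in (3) are the ones that Favre \cite{Fa} showed to have no stable model. Thus they account for every failure of stabilization in this setting:

\begin{corollary}
A resonant map that preserves no fibration is either algebraically stable on a normal projective model, or birationally conjugate to a quotient of one of Favre's monomial maps.
\end{corollary}

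Our second theorem determines the growth of degrees for all surface maps. In particular, Silverman's conjecture holds on $\P^2$.

\begin{theorem}\label{degthm}
For every dominant rational self-map $f$ of a complex projective surface there is an $\ell\in\{0,1,2\}$ with $\deg(f^n)\asymp n^\ell\lambda_1^n$. If $\ell>0$, then $f$ preserves a fibration of genus $0$ or $1$, and the genus is $1$ when $\ell=2$.
\end{theorem}

We do not settle the conjecture for $d\ge3$. There we prove the following partial result, by a different method.

\begin{theorem}\label{highdim}
Let $d$ be arbitrary and $\lambda_1>1$. Suppose that some iterate of $f$ is ramified along a smooth prime divisor $E$ of a smooth birational model $Y$ of $X$, and that $K_Y+E$ has Iitaka dimension at least $1$. Then $\deg(f^n)\asymp\lambda_1^n$, or $f$ preserves a fibration.
\end{theorem}

\noindent{\bf In the literature.} For polynomial maps of $\C^2$, the growth of degrees and the classification of the resonant case are due to Favre and Jonsson \cite{FJ2,FJ3}. Dang and Favre \cite{DaF} extended the theorem of \cite{BFJ} to all dimensions, assuming $\lambda_2<\lambda_1^2$. Recently Hu \cite{Hu} proved that $\deg(f^n)=O(n^{2d-2}\lambda_1^n)$ for every $f$. This shows that Silverman's exponent is finite, and leaves its integrality open. Holomorphic self-maps of normal surfaces, as in (2), have been studied in depth by Nakayama \cite{Na}.

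Several of our tools are borrowed. The Picard--Manin space is used as in \cite{BFJ,Ca}. Section \ref{unb} adapts the use of Noether's inequality by Blanc and Cantat \cite{BC}, and a Noetherianity argument of Cantat and Xie \cite{CX}. The classes $Z_v$ and the fixed point argument of Section \ref{aff} come from Favre--Jonsson \cite{FJ2,FJ3} and Abboud \cite{Ab}. Section \ref{high} rests on the algebraicity criterion of Campana and P\u aun \cite{CP}.

\vspace{0.05in}
\noindent{\bf Motivation.} Resonance is common among natural examples. The two-dimensional maps of \cite{KR} have $\lambda_2=4$, and outside of three birational conjugacy classes they have $\lambda_1=2$. Resonance is also exactly the case in which the spectral gap of \cite{BFJ} disappears. The normalized pullback is then an isometric embedding of an infinite-dimensional hyperbolic space, and an abstract isometry can produce any real exponent $\ell\in[0,2]$. We exclude these exponents using the canonical class, which can only decrease under pushforward.

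\vspace{0.05in}
\noindent{\bf Outline.} Section \ref{coh} constructs an invariant nef class $\theta$ and reduces Theorems \ref{main} and \ref{degthm} to three propositions. Section \ref{cart} treats invariant classes that live on a single model. The case $\theta^2=0$ occupies Section \ref{unb}, and degrees of fibered maps are computed in Section \ref{fib}. The case $\theta^2>0$ occupies Sections \ref{stab} and \ref{aff}. Theorem \ref{highdim} is proved in Section \ref{high}, and Section \ref{data} lists examples.

\section{Action on cohomology}\label{coh}

Until Section \ref{high}, $X$ is a surface. We recall the formalism of \cite{BFJ}. A {\em model} is a smooth projective surface $Y$ with a birational morphism to $X$. A {\em prime divisor} is an irreducible curve $E$ on some model, identified with its strict transforms; it is {\em exceptional} if it is contracted in $X$. We write $E_Y$ for the corresponding curve on $Y$. A {\em Cartier} divisor or class is a real divisor or numerical class on some model, identified with its pullbacks.

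The Picard--Manin space $\ZZ$ consists of the sums
\[
\alpha=\alpha_X-\sum m_pe_p,\qquad \alpha_X\in\NS(X)_\R,\quad \sum m_p^2<\infty,
\]
where $p$ runs over the proper and infinitely near points of $X$ and $e_p$ is the exceptional class. Each $\alpha$ has a trace $\alpha_Y$ on each model. It is {\em nef} if all its traces are, and then $m_p\ge0$. The nef classes with $\alpha\cdot H=1$ form a weakly compact set. The intersection form has signature $(1,\infty)$. Hence nonzero classes in the closed positive cone, which contains the nef cone, satisfy
\begin{equation}\label{hodge}
(\alpha\cdot\beta)^2\ge\alpha^2\beta^2,\qquad (\alpha\cdot\beta)\,\gamma^2\le2(\alpha\cdot\gamma)(\beta\cdot\gamma),
\end{equation}
with equality in the first relation only if $\alpha$ and $\beta$ are proportional.

The operators $f^*$ and $f_*$ are bounded and adjoint on $\ZZ$. They preserve nef classes and Cartier classes, and $f_*f^*=\lambda_2$. The map $f$ also acts on the set of prime divisors, surjectively and with finite fibers. If $r(E)$ and $\delta(E)$ are the ramification index and the degree of $f$ along $E$, then $\sum_{f(E')=E}r(E')\delta(E')=\lambda_2$. For a Cartier divisor $M$,
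\[
\ord_{E}f^*M=r(E)\ord_{f(E)}M,\qquad \ord_Ef_*M=\sum_{f(E')=E}\delta(E')\ord_{E'}M.
\]
For $\alpha$ nef, put
\[
K\cdot\alpha:=\sup_YK_Y\cdot\alpha=K_X\cdot\alpha+\sum m_p\in(-\infty,\infty].
\]
If $f$ lifts to a morphism $Y'\to Y$, then $K_{Y'}-f^*K_Y$ is effective. Therefore
\begin{equation}\label{Kpush}
K\cdot f_*\alpha\le K\cdot\alpha.
\end{equation}

From now until Section \ref{high}, $f$ is resonant. Put
\[
\lambda:=\lambda_1,\qquad U:=f^*/\lambda,\qquad V:=f_*/\lambda,\qquad a_n:=H\cdot U^nH.
\]
Then $U$ preserves the intersection form and $VU=1$. By (\ref{hodge}), $a_n\ge H^2$ and $a_{n+1}\asymp a_n$.

\begin{lemma}\label{theta}
\begin{enumerate}
\item[(i)] A nef class fixed by $V^k$ is fixed by $U^k$.
\item[(ii)] There is a nef class $\theta\ne0$ with $U\theta=V\theta=\theta$ and $K\cdot\theta\le0$, such that $\theta^2>0$ if and only if $(a_n)$ is bounded.
\end{enumerate}
\end{lemma}

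\begin{proof}
If $V^k\alpha=\alpha$, then $U^k\alpha\cdot\alpha=\alpha^2=(U^k\alpha)^2$. So $U^k\alpha$ is proportional to $\alpha$, and $VU=1$ gives (i).

Let $\theta$ be a weak limit, as $t\to1^-$, of $\sum t^nV^nH/\sum t^na_n$. The denominator tends to infinity, so $V\theta=\theta$. By (\ref{Kpush}), $K_Y\cdot V^nH\le\lambda^{-n}K_X\cdot H$ for every $Y$, so $K\cdot\theta\le0$.

If $\theta^2>0$, then (\ref{hodge}) with $\gamma=\theta$ bounds $a_n$. Conversely, $U^nV^nH$ is the orthogonal projection of $H$ to $U^n\ZZ$, whose orthogonal complement is negative definite. Hence $(V^nH)^2\ge H^2$ and $V^nH\cdot V^mH\ge H^2$. If $(a_n)$ is bounded, the squares of our averages are therefore bounded below. The square is weakly upper semicontinuous, so $\theta^2>0$.
\end{proof}

We fix such a class $\theta$. For a nef class $\alpha$ and a prime divisor $E$, put $\alpha(E):=\inf_Y\alpha\cdot E_Y$.

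\begin{lemma}\label{mass}
If $\alpha$ is nef and $U\alpha=\alpha$, then $\lambda\,\alpha(E)=\delta(E)\,\alpha(f(E))$ for every prime divisor $E$.
\end{lemma}

\begin{proof}
Let $f(E')=E$. The effective divisor $f_*E'_Y$ contains $E$ with multiplicity $\delta(E')$, so $\lambda\alpha(E')\ge\delta(E')\alpha(E)$. Using $f^*E_Y$ in the same way,
\[
\lambda\alpha(E)\ge\sum_{f(E')=E} r(E')\alpha(E')\ge\sum_{f(E')=E} r(E')\delta(E')\alpha(E)/\lambda=\lambda\alpha(E).
\]
All these inequalities are thus equalities.
\end{proof}

To find an invariant fibration, it suffices to find a subfield of $\C(X)$ of transcendence degree one that $f^*$ maps into itself. Suppose $f$ preserves a fibration, with fiber class $F$ and base map $g$. Then $f^*F=\deg(g)F$ and $f_*F=(\lambda^2/\deg g)F$. Neither factor exceeds $\lambda$, so $\deg g=\lambda$ and $f$ has degree $\lambda>1$ on fibers. The fibers have genus $0$ or $1$, and (1) holds.

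A surface of general type has no resonant maps. If $\kappa(X)=1$, or if $X$ is irrational and ruled, then $f$ preserves the Iitaka or the Albanese fibration. When proving Theorem \ref{main} we may therefore assume that {\em $X$ is rational, or minimal with $\kappa(X)=0$}. In the second case $K_X\equiv0$, so every nef class with $K\cdot\alpha\le0$ lies in $\NS(X)_\R$.

The next five sections prove the following statements.

\begin{proposition}\label{Pa}
If $\theta^2=0$, then $f$ preserves a fibration.
\end{proposition}

\begin{proposition}\label{Pb}
If $f$ preserves a fibration, then $a_n\asymp n^\ell$ with $\ell\in\{0,1,2\}$, and $\ell\le1$ when the fibers have genus $0$.
\end{proposition}

\begin{proposition}\label{Pc}
If $\theta^2>0$, then one of {\rm(1), (2), (3)} holds.
\end{proposition}

\noindent{\em Proof of Theorems \ref{main} and \ref{degthm}, given these propositions.} Theorem \ref{main} follows from Lemma \ref{theta} and Propositions \ref{Pa} and \ref{Pc}. For resonant maps, Theorem \ref{degthm} follows from Theorem \ref{main} and Proposition \ref{Pb}. The other maps are covered by the results of \cite{BFJ,Gi,DF} quoted in the introduction. \qed

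\section{Invariant Cartier classes}\label{cart}

A set of prime divisors is {\em totally invariant} if it equals its preimage under $f$.

\begin{lemma}\label{big}
Conclusion {\rm(2)} holds in each of the following cases.
\begin{enumerate}
\item[(i)] Contracting a negative definite set of curves on some model gives a normal surface $S$ whose set of curves is totally invariant.
\item[(ii)] Some nef Cartier class $\alpha$ with $\alpha^2>0$ is fixed by a power of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), a curve on the normalized graph of $f:S\dashrightarrow S$ is contracted by one projection if and only if it is contracted by the other. No curve is contracted by both, so both projections are finite. By Zariski's main theorem, $f$ is holomorphic on $S$. A normal Moishezon surface with a surjective holomorphic self-map of degree greater than one is projective \cite[Theorem B]{Na}. (This is our only use of \cite{Na}.)

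In case (ii), replace $\alpha$ by the sum of its $U$-orbit, and choose a model on which it lives. Contract the curves orthogonal to $\alpha$. The remaining curves are the prime divisors with $\alpha(E)>0$, so (i) applies by Lemma \ref{mass}.
\end{proof}

\begin{lemma}\label{iso}
If $G\ne0$ is an integral nef Cartier class with $G^2=0$ and $UG=G$, then $f$ preserves a fibration.
\end{lemma}

\begin{proof}
Here $\lambda$ is an integer, and $K\cdot G\le0$ by (\ref{Kpush}). If $G$ is proportional to the fiber class $F$ of a fibration, then $F\cdot f_*F=0$, so $f$ maps fibers to fibers. This is always the case when $\kappa(X)=0$, by the classification of surfaces. It is also the case when $X$ is rational and some multiple of $G$ moves. So suppose that $G$ lives on a rational surface $Y$ and that no multiple of $G$ moves. We will reach a contradiction.

By Riemann--Roch, $K_Y\cdot G=0$. Contract $(-1)$-curves orthogonal to $G$ until none is left. Then $K_Y+3G$ is nef by the cone theorem. It is orthogonal to $G$, so $G$ is a positive multiple of $-K_Y$. By Riemann--Roch again, there is a $2$-form $\omega$ with divisor $-C$, where $C$ is effective. We have $h^0(mC)=\chi(mC)=1$ and $h^1(mC)=0$ for all $m\ge0$. The restriction sequences then show that
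\[
N:=\OO(C)|_C\quad\text{is not torsion.}
\]
The divisors $f^*C$ and $\lambda C$ are linearly equivalent, hence equal. Also $f^*\omega\in H^0(K_Y+\lambda C)=\C\omega$, say $f^*\omega=c\,\omega$.

Let $s$ be the section defining $C$, choose a smooth metric on $\OO(C)$, and put
\[
I(R):=\int_{\log\|s\|\ge-R}\omega\wedge\overline\omega.
\]
Since $\log\|s\circ f\|=\lambda\log\|s\|+O(1)$, a change of variables gives
\[
|c|^2I(R-O(1))\le\lambda^2I(\lambda R)\le|c|^2I(R+O(1)).
\]
So $I$ grows polynomially. A pole of $\omega$ of order at least two on any model would make it grow exponentially, so $(Y,C)$ is log canonical. Being a connected nodal anticanonical curve, $C$ is elliptic or a cycle of rational curves. Accordingly $I(R)$ is asymptotic to a multiple of $R^j$, with $j=1$ or $2$. Hence $|c|^2=\lambda^{2+j}$, and $c\ne\lambda$.

The group $\Pic^0(C)$ is an elliptic curve or $\C^*$. It contains $N$, and is unchanged when $C$ is replaced by its reduced preimage on a higher model. So $f^*$ induces an endomorphism $\varphi$ of $\Pic^0(C)$, with $\varphi(N)=N^\lambda$. The Lie algebra $H^1(\OO_C)\cong H^2(Y,\OO(-C))$ is dual to $H^0(K_Y+C)=\C\omega$, and pullback is dual to the trace. As $f_*\omega=(\lambda^2/c)\omega$, the derivative of $\varphi$ is $\lambda^2/c\ne\lambda$. Thus $\varphi-[\lambda]$ has finite kernel, and $N$ is torsion. This is the desired contradiction.
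\end{proof}

\section{Unbounded growth}\label{unb}

This section proves Proposition \ref{Pa}. By Lemma \ref{iso}, it suffices to show that $\theta$ is proportional to an integral Cartier class. By a {\em cusp} we mean a nonzero integral Cartier class $G$ in the closed positive cone with $G^2=0$.

\begin{lemma}\label{thick}
There is an absolute constant $C$ with the following property. Let $L$ be a nef class on a smooth rational surface $Y$, with $L^2>0$ and $K_Y\cdot L\le0$. Then one of the following exists in $\NS(Y)$:
\begin{itemize}
\item a cusp $G$ with $G\cdot L<\frac13\sqrt{L^2}$;
\item a class $P$ with $P\cdot L\le C\sqrt{L^2}$, and such that $P-H'$ is effective, where $H'$ is the pullback of a line under some birational map $Y\dashrightarrow\P^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Run the minimal model program on $Y$ with scaling of $L$, and rescale $L$ so that the last threshold is $1$. We obtain a contraction to $Y_0=\P^2$ or $\F_n$, with
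\[
L=-K_{Y_0}+bF-\sum m_ie_i,\qquad b\ge0,\quad0\le m_i\le1.
\]
Here $F$ is the fiber of $\F_n$, and $b=0$ on $\P^2$. Put $k=K_{Y_0}^2$ and $u=-K_Y\cdot L=k+2b-\sum m_i\ge0$. Then
\[
\eta:=L^2=u+2b+\sum m_i(1-m_i).
\]

Suppose $\eta<1/81$, and let $J=\{i:m_i>1/2\}$. Both $\sum_{i\in J}(1-m_i)$ and $\sum_{i\notin J}m_i$ are at most $2\eta$, and $|\sum m_i-k|\le\eta$. Hence $|J|=k$. The class $G=-K_{Y_0}-\sum_{i\in J}e_i$ has square zero, and
\[
0\le G\cdot L=u+\sum_{i\notin J}m_i\le3\eta<\tfrac13\sqrt\eta.
\]
So $G$ is the required cusp.

Suppose $\eta\ge1/81$. On $\P^2$, take $P=H'$ to be a line. On $\F_n$ we have $F\cdot L=2$, so $F$ is the required cusp unless $\eta\le36$. In that case $b\le18$, and $n\le20$ because $-K_{Y_0}+bF$ is nef. For each such $n$, fix a birational map $\F_n\dashrightarrow\P^2$ and a class $P$ on $\F_n$ dominating its $H'$. Then $P\cdot L$ is bounded.
\end{proof}

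\begin{lemma}\label{noeth}
Given $C'$ and $\lambda$, there is an $N$ such that any dominant $g:\P^2\dashrightarrow\P^2$ satisfying $\deg(g^n)\le C'\lambda^n$ for $n\le N$ satisfies this for all $n$.
\end{lemma}

\begin{proof}
The dominant maps of degree at most $C'\lambda$ are parametrized by a quasi-projective variety of triples of polynomials. The condition $\deg(g^n)\le C'\lambda^n$ says that the triple defining $g^n$ has a common factor of at least a given degree. It is therefore closed, and a decreasing sequence of closed sets stabilizes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pa}]
The sequence $(a_n)$ is unbounded by Lemma \ref{theta}.

Suppose $\kappa(X)=0$. Then $\theta$ lies in $\{\beta\in\NS(X)_\R:U^2\beta=\beta\}$, which is a rational subspace since $\lambda^2\in\Z$. A class of positive square in this subspace would bound $a_n$, by (\ref{hodge}). So the form on it is negative semidefinite with kernel $\R\theta$, and this line is rational.

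Now let $X=\P^2$, let $H$ be a line, and normalize $\theta\cdot H=1$. Suppose $\theta$ is not proportional to a cusp. For $s>0$ put $L_s=H+s\theta$, so that $L_s^2=1+2s$ and $K\cdot L_s\le0$. For each primitive cusp $G$, the open set
\[
\bigl\{s: G\cdot L_s<\tfrac12\sqrt{L_s^2}\bigr\}
\]
is bounded, because $G\cdot\theta>0$. These sets are pairwise disjoint by (\ref{hodge}), because distinct primitive cusps have $G\cdot G'\ge1$. A half-line is connected, so there are arbitrarily large $s$ outside all of them.

Take such an $s$, and put $L=L_s$. Apply Lemma \ref{thick} to a trace $L_Y$ with $L_Y^2\le2L^2$. The first alternative is excluded, so we obtain $H'$ with $H'\cdot L\le2C\sqrt{L^2}$. For every $n$ with $a_n\le s$ we have $L\cdot U^nL=a_n+2s\le2L^2$. Two applications of (\ref{hodge}) then give
\[
U^nH'\cdot L\le4\,H'\cdot L,\qquad H'\cdot U^nH'\le32C^2.
\]
Thus the conjugate $g$ of $f$ by the birational map defining $H'$ has $\deg(g^n)\le32C^2\lambda^n$ for these $n$. Take $s\ge\max_{n\le N}a_n$, with $N$ given by Lemma \ref{noeth} for $C'=32C^2$. The bound then holds for all $n$, so $(a_n)$ is bounded, a contradiction.
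\end{proof}

\section{Computing degree growth}\label{fib}

This section proves Proposition \ref{Pb}. We may assume that the invariant fibration $X\to B$ is a relatively minimal morphism. Let $F$ be the fiber class and $g$ the base map, and rescale $H$ so that $H\cdot F=1$.

Minus the intersection form makes $\HH:=F^\perp/\R F$ a Hilbert space. On it, $U$ is an isometric embedding with adjoint $V$. Let $b\in\HH$ be the image of $UH-H$, and put $s_n=\sum_{j<n}U^jb$. Then
\begin{equation}\label{sn}
\|s_n\|^2=2a_n-2H^2,\qquad V^ns_n=\sum_{j=1}^nV^jb=H-V^nH\quad\text{in }\HH.
\end{equation}
For $y\in B$, let $\HH_y$ be the closure of the space of Cartier divisors lying over $y$. The $\HH_y$ are mutually orthogonal, and their sum, the {\em vertical part}, is invariant under $U$ and $V$. So is its orthogonal complement $\HH_0$, which has finite dimension and vanishes when the fibers have genus $0$. The $\HH_0$-component of $s_n$ is bounded or has norm $\asymp n$. It remains to show that the squared norm of the vertical component is bounded or $\asymp n$.

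\begin{lemma}\label{hilb}
Work in a summand of $\HH$ invariant under $U$ and $V$. If $V^ns_n$ is bounded, then $\|s_n\|^2$ is bounded or $\asymp n$.
\end{lemma}

\begin{proof}
The affine map $z\mapsto V(z+b)$ has a bounded orbit. By weak compactness it has a fixed point $z$. Then $w=b+z-Uz$ satisfies $Vw=0$, so the vectors $U^jw$ are pairwise orthogonal, and $s_n=U^nz-z+\sum_{j<n}U^jw$.
\end{proof}

The proof of the next lemma uses the record times of Karlsson \cite{Kar}.

\begin{lemma}\label{tree}
Let $(x_n)$ be an unbounded orbit of a $1$-Lipschitz self-map of a subset of a real tree. Then $\dist(x_0,x_n)\to\infty$.
\end{lemma}

\begin{proof}
Write $|x|=\dist(x_0,x)$, and let $m$ be a time with $|x_m|=\max_{j\le m}|x_j|$. For $k\le m$ we have $\dist(x_k,x_m)\le|x_{m-k}|\le|x_m|$. So $[x_0,x_k]$ and $[x_0,x_m]$ overlap in length at least $|x_k|/2$. Consequently all subsequences that tend to infinity converge to the same end, and its Busemann function $h$ satisfies $h(x_k)\le h(x_0)$. Starting the argument at $x_j$ shows that $h(x_k)$ is nonincreasing. The steps are bounded, so the orbit passes within a fixed distance of points arbitrarily far along the ray from $x_0$ to the end. Hence $h(x_k)\to-\infty$.
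\end{proof}

\begin{proof}[Proof of Proposition \ref{Pb}]
Suppose the fibers have genus $1$, so that $K_X$ is numerically a multiple of $F$. The nef classes $V^nH$ have degree $1$ on $F$. By (\ref{Kpush}), their multiplicities $m_p$ have bounded sum. Their intersections with the components of fibers of $X$ lie in $[0,1]$. So the vertical part of $H-V^nH$ is bounded, and Lemma \ref{hilb} applies by (\ref{sn}).

Suppose the fibers have genus $0$. Let $\mathcal E\subset B$ be the largest finite set with $g^{-1}(\mathcal E)=\mathcal E$. It has at most two points, which we may assume fixed after replacing $f$ by $f^2$. Each $\HH_y$ with $y\in\mathcal E$ is invariant under $U$ and $V$, and so is the sum of the other $\HH_y$.

Over a small disc around $y$, the map $f$ has degree $\lambda\deg_yg$. So $V:\HH_y\to\HH_{g(y)}$ has norm at most $(\deg_yg/\lambda)^{1/2}$. For $y\notin\mathcal E$, the ratio $\deg_y(g^j)/\lambda^j$ decays exponentially. Since $b$ has finitely many nonzero components, Lemma \ref{hilb} applies to $\bigoplus_{y\notin\mathcal E}\HH_y$.

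Finally fix $y\in\mathcal E$, and work in $\HH_y$. Let $E_0$ be the fiber of $X$ over $y$, and $E_n=f^n(E_0)$. For a prime divisor $E$ over $y$, let $\mu_E$ be its multiplicity in the fiber. For a Cartier divisor $u$ over $y$, put $u(E)=\ord_E(u)/\mu_E$. Then
\[
H\cdot u=u(E_0),\qquad (Uu)(E)=u(f(E)).
\]
On each model the dual graph of the fiber is a tree. If $u$ lives on this model, then $\|u\|^2=\sum\mu_E\mu_{E'}(u(E)-u(E'))^2$, summed over the edges. Define $\xi_E\in\HH_y$ by $\langle\xi_E,u\rangle=u(E)-u(E_0)$. Then $\dist(E,E'):=\|\xi_E-\xi_{E'}\|^2$ is the tree metric with edge lengths $1/\mu_E\mu_{E'}$. Since $V(\xi_E-\xi_{E'})=\xi_{f(E)}-\xi_{f(E')}$, the map $f$ is $1$-Lipschitz for this metric.

By (\ref{sn}), $V^ns_n=\xi_{E_n}$. If $(E_n)$ is bounded, Lemma \ref{hilb} applies. Otherwise $\dist(E_0,E_n)\to\infty$ by Lemma \ref{tree}. We have
\[
\|s_{n+1}\|^2-\|s_n\|^2=\|b\|^2+2\langle V^ns_n,b\rangle=\|b\|^2+2\bigl(b(E_n)-b(E_0)\bigr).
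\]
The function $E\mapsto b(E)$ factors through the retraction to the dual graph of a model on which $b$ lives. The steps of $(E_n)$ are bounded, so the retraction of $E_n$ is eventually constant, and hence so is the increment above. This constant is positive, because $\|s_n\|^2\ge\dist(E_0,E_n)\to\infty$. Thus $\|s_n\|^2\asymp n$.
\end{proof}

\section{Algebraic stability}\label{stab}

In this section and the next we prove Proposition \ref{Pc}, so $\theta^2>0$. If $\kappa(X)=0$, then $\theta$ is Cartier and Lemma \ref{big} applies. From now on $X$ is rational.

Let $\BB$ be the set of prime divisors that either have $\theta(E)=0$ or lie on a totally invariant periodic cycle. By Lemma \ref{mass}, $\BB$ is totally invariant. We will show that the prime divisors outside $\BB$ are the curves of an open surface.

\begin{lemma}\label{atoms}
All but finitely many exceptional divisors belong to $\BB$.
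\end{lemma}

\begin{proof}
Let $\tau(E)$ be the supremum of $\ord_E(M)/(\theta\cdot M)$ over nonzero effective nef Cartier divisors $M$, and put $w(E)=\tau(E)\theta(E)$.

Let $E$ be exceptional, with center $x\in X$ and log discrepancy $\ld(E)\ge2$. Since $M$ is nef,
\[
\ord_EM\le\ord_EM_X\le\ld(E)\operatorname{mult}_xM_X.
\]
The multiplicity is $O(H\cdot M)$, hence $O(\theta\cdot M)$ by (\ref{hodge}). So $\tau(E)=O(\ld(E))$. Intersecting $K_Y-K_X$ with $\theta$ and using $K\cdot\theta\le0$ shows that $\sum(\ld(E)-1)\theta(E)$ converges. Therefore
\begin{equation}\label{wsum}
\sum_{E\text{ exceptional}}w(E)<\infty.
\end{equation}
Pulling back and pushing forward $M$, and using Lemma \ref{mass}, we find
\[
\frac{r(E)\delta(E)}{\lambda^2}\,w(f(E))\le w(E)\le w(f(E)).
\]
So $w$ does not decrease along forward orbits, and the total weight of $f^{-1}(E)$ is at least $w(E)$.

By (\ref{wsum}), each forward orbit contains only finitely many exceptional divisors with $\theta(E)>0$. Discard those lying in the forward orbits of the finitely many curves of $X$ that $f$ contracts. Let $E$ be any remaining exceptional divisor with $\theta(E)>0$. Its backward orbit is entirely exceptional. If $E$ were not periodic, the sets $f^{-n}(E)$ would be disjoint, each of weight at least $w(E)>0$, contradicting (\ref{wsum}). The same reasoning applies to every iterated preimage of $E$. So the cycle of $E$ is totally invariant.
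\end{proof}

After blowing up $X$, we assume that {\em every exceptional divisor belongs to $\BB$}.

\begin{lemma}\label{logK}
Let $D$ be a simple normal crossing divisor on a model $Y$, with components in $\BB$. Then $(K_Y+D)\cdot\theta\le0$ and $h^0(K_Y+D)\le1$.
\end{lemma}

\begin{proof}
Only finitely many curves of $X$ in $\BB$ have $\theta(E)>0$. Indeed, the cycle of such a curve either contains a contracted curve of $X$ or lies in $X$. In the latter case it contains a ramification curve: along a cycle of length $k$ we have $\prod\delta=\lambda^k$ by Lemma \ref{mass}, while $\prod r\delta=\lambda^{2k}$.

Let $\sigma$ be the supremum of $(K_Y+D)\cdot\theta$ over all such pairs. On a higher model $Y'$, the reduced preimage $D'$ of $D$ satisfies $K_{Y'}+D'\ge K_Y+D$. The exceptional part of $D'$ is at most $K_{Y'}-K_X$. Taking $Y'$ higher and higher, we get
\[
\sigma\le-K_X\cdot\theta+\sum_{E\in\BB,\ E\subset X}\theta(E)<\infty.
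\]
Now lift $f$ to a morphism $Y'\to Y$ such that the reduced preimage $D'$ of $D$ under $f$ has simple normal crossings. The components of $D'$ are in $\BB$, and $K_{Y'}+D'\ge f^*(K_Y+D)$. Hence $\sigma\ge\lambda\sigma$, so $\sigma\le0$. The last assertion follows because a pencil has positive intersection with $\theta$.
\end{proof}

\begin{lemma}
Only finitely many curves of $X$ belong to $\BB$.
\end{lemma}

\begin{proof}
Otherwise, the rational functions whose zeros and poles on $X$ lie in $\BB$ form a group of infinite rank modulo constants. Their logarithmic differentials span an infinite-dimensional space. Suppose two of these forms, $\omega_1$ and $\omega_2$, have $\omega_1\wedge\omega_2\ne0$. Any third one is $g_1\omega_1+g_2\omega_2$, where each $g_i$ is a ratio of two sections of some $K_Y+D$. The $g_i$ are constant by Lemma \ref{logK}, which is a contradiction.

So all these functions factor through a single fibration, and infinitely many of its fibers lie in $\BB$. Let $F$ be the fiber class. Lemma \ref{logK}, applied to $k$ smooth fibers, gives $(K_Y+kF)\cdot\theta\le0$ for all $k$. This is impossible, as $F\cdot\theta>0$.
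\end{proof}

Let $D_\BB$ be the union of the curves of $X$ in $\BB$. After a further blow up it has simple normal crossings. There are three cases.

If $D_\BB$ is empty or negative definite, then (2) holds by Lemma \ref{big}(i).

Suppose $D_\BB$ is negative semidefinite but not definite. It then supports an effective integral nef divisor $G\ne0$ with $G^2=0$. The nef divisor $G+f^*G$ is supported on $\BB$, so its trace on $X$ is supported on $D_\BB$, and its square cannot be positive. Hence $UG$ is proportional to $G$. Intersecting with $\theta$ gives $UG=G$, and (1) holds by Lemma \ref{iso}.

In the remaining case, one connected component $D$ of $D_\BB$ carries a divisor of positive square. It is then the support of an effective integral divisor $G$ that is positive on each component of $D$. By \cite{Go}, contracting the complete curves in $X\setminus D$ gives a normal affine surface $S$. These complete curves include the other components of $D_\BB$, so no curve of $S$ belongs to $\BB$.

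Let $\pi:Y\to X$ be a model on which $f$ lifts to a morphism $f':Y\to X$. The support of the big and nef divisor $f'^*G$ is connected, consists of curves in $\BB$, and meets $\pi^*G$. So $f'^{-1}(D)\subset\pi^{-1}(D)$. Conversely, $f'(\pi^{-1}(D))$ is a connected curve with components in $\BB$ that contains $D$, so it equals $D$. Therefore
\[
f'^{-1}(D)=\pi^{-1}(D),
\]
and $f$ induces a {\em finite} morphism $S\to S$. It remains to classify these.

\section{Affine surfaces}\label{aff}

We keep $S$, $D$ and $G$ as above. Since $X$ is rational and $D$ is connected, $h^0(K_X+D)$ is the arithmetic genus of $D$. By Lemma \ref{logK} it is $0$ or $1$. The next two lemmas complete the proof of Proposition \ref{Pc}.

\begin{lemma}\label{genusone}
If $h^0(K_X+D)=1$, then one of {\rm(1), (2), (3)} holds.
\end{lemma}

\begin{proof}
Let $\omega$ span $H^0(K_X+D)$, and put $Z=\operatorname{div}(\omega)+D\ge0$. By Lemma \ref{logK}, each component of $Z$ is orthogonal to $\theta$. So the support of $Z$ is negative definite and lies in $\BB$. In particular, $\omega$ does not vanish on the smooth locus $S^\circ$ of $S$, and $S^\circ$ has logarithmic Kodaira dimension $0$. The form $f^*\omega$ is a multiple of $\omega$. By purity of the branch locus, $f$ is \'etale over $S^\circ$.

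We next describe $S$ near infinity. The curve $D$ contains a unique $D_0$ that is an elliptic curve or a cycle of rational curves, and $\omega$ has poles exactly along $D_0$. The divisor $Z_0=\operatorname{div}(\omega)+D_0$ is effective and disjoint from $D_0$. If it is nonzero, some component $C$ has $K\cdot C=Z_0\cdot C<0$, so $C$ is a $(-1)$-curve. Contracting such curves, we reach $K+D_0\sim0$. Any further component of $D$ that meets $D_0$ comes from $Z$, so it has negative square, and it has negative canonical degree. It is again a $(-1)$-curve, and we contract it. In the end the boundary is $D_0$. A neighborhood of infinity in $S$ therefore retracts to a circle bundle over a torus, or to a torus bundle over a circle. Its fundamental group is metabelian.

Let $\Pi=\pi_1(S^\circ)$. A connected finite cover of $S^\circ$ extends to a normal affine surface, which is connected at infinity. So every finite quotient of $\Pi$ is metabelian. The iterates of $f$ give connected covers of unbounded degree, so $\Pi/\Pi''$ is infinite. Hence either $\Pi$, or its derived subgroup $\Pi'$, has finite index and infinite abelianization. Let $\widetilde S\to S^\circ$ be the corresponding Galois cover, with group $\Delta$. The set $f^{-1}(S^\circ)$ is the complement of finitely many points in $S^\circ$, so $f$ induces an endomorphism of $\Pi$. This endomorphism preserves $\Pi'$, so $f$ lifts to a self-map $\tilde f$ of $\widetilde S$, defined off a finite set.

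The quasi-Albanese variety $J$ of $\widetilde S$ has positive dimension, and $\tilde f$ and $\Delta$ act on it by affine maps. Since $\widetilde S$ has logarithmic Kodaira dimension $0$, Kawamata's theorem \cite[Theorem 28, Corollary 29]{Kaw} says that $\widetilde S\to J$ is dominant, and birational if $\dim J=2$. Suppose that $J$, or its maximal abelian quotient, is a curve. The $\Delta$-invariant functions on this curve then define an $f$-invariant fibration of $X$. If $J$ is an abelian surface, then $f$ is holomorphic on $J/\Delta$ and (2) holds.

Otherwise $J=(\C^*)^2$, and $f$ is conjugate to a quotient of a monomial map with some matrix $A$. We have $|\det A|=\lambda^2$ and $\|A^n\|\asymp\deg(f^n)\asymp\lambda^n$. So $A$ is diagonalizable, with both eigenvalues of modulus $\lambda$. If no power of $A$ is scalar, then (3) holds. If $A^k=\lambda^k\,\mathrm{Id}$, take a $\Delta$-invariant ample class on a $\Delta$-equivariant toric compactification of $J$. It descends to a big nef Cartier class fixed by $U^k$, and Lemma \ref{big} gives (2).
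\end{proof}

\begin{lemma}
If $h^0(K_X+D)=0$, then {\rm(1)} or {\rm(2)} holds.
\end{lemma}

\begin{proof}
Here $D$ is a tree of rational curves. Any two units of $\OO(S)$ have proportional logarithmic differentials, so they are algebraically dependent. If there are nonconstant units, they define an invariant fibration. We assume that there are none. On every model, the curves at infinity (those over $D$) are then independent in $\NS$, and the intersection form on their span is nondegenerate and Lorentzian.

We recall some standard facts from \cite{FJ1,FJ2,Ab}. Let $\VV$ be the compact space of real semivaluations of $\OO(S)$ centered on $D$, normalized by $v(G)=1$. It is the inverse limit of the dual trees $\Gamma_Y\subset\VV$ of the curves at infinity on the models $Y$, under retractions $\rho_Y$. Its points are divisorial, irrational, infinitely singular, or curve valuations. Since $f$ is finite, $v\mapsto f_*v/(f_*v)(G)$ is a continuous map $\Phi:\VV\to\VV$.

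Each $v\in\VV$ defines, on every model, a divisor $Z_v$ supported at infinity, by the rule $Z_v\cdot M=v(M)$ for all $M$ supported at infinity. These divisors are compatible with pushforward, and $f_*Z_v=Z_{f_*v}$. The class $Z_v$ is Cartier when $v$ is divisorial, and lies outside $\ZZ$ when $v$ is a curve valuation. The set
\[
\TT:=\{v\in\VV:Z_v\text{ is nef on every model}\}
\]
is compact and $\Phi(\TT)\subset\TT$.

\smallskip
{\em Step 1: $\TT\cap\Gamma_Y$ is a nonempty subtree, equal to $\{v\in\Gamma_Y:Z_v^2\ge0\}$.} The divisors at infinity on toroidal blow ups of $Y$ are piecewise affine functions on $\Gamma_Y$. Their intersection form is minus the Dirichlet form plus a sum of point evaluations. Their closure in $\ZZ$ is thus the Sobolev space $H^1(\Gamma_Y)$, and $Z_v$ represents evaluation at $v\in\Gamma_Y$.

We have $Z_v^2\ge0$ exactly when no function vanishing at $v$ has positive square. Split such a function over the components of $\Gamma_Y\setminus\{v\}$, and truncate it near $v$. This shows that $Z_v^2\ge0$ exactly when $v$ lies in the convex hull of the support of every function of positive square. Any two of these hulls meet, since two classes of positive square are never orthogonal. By Helly's theorem for trees, their intersection is a nonempty subtree.

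Let $v$ be in this subtree, and let $N=\max(-Z_v,0)$. Since $Z_v(v)=Z_v^2\ge0$, we have $N\cdot Z_v=N(v)=0$. Also $N$ is orthogonal to $\max(Z_v,0)$, so $N^2=0$. Hence $N=0$ or $Z_v=-N$, and the latter contradicts $Z_v\cdot G=1$. So $Z_v$ is effective. It is nonnegative on the curves at infinity, so it is nef.

\smallskip
{\em Step 2: a fixed point.} For $v\in\TT$, the class $Z_{\rho_Y(v)}$ is the orthogonal projection of $Z_v$ to $H^1(\Gamma_Y)$, so its square is at least $Z_v^2$. Thus $\rho_Y\circ\Phi$ maps the tree $\TT\cap\Gamma_Y$ to itself, and has a fixed point there. A cluster point of these, as $Y$ varies, is a fixed point $u\in\TT$ of $\Phi$. Intersecting with $\theta$ shows that $f_*u=\lambda u$. So $VZ_u=Z_u$, and $UZ_u=Z_u$ by Lemma \ref{theta}.

Let $w$ run over the valuations with $f_*w=f_*u$, and let $n_w$ be their local degrees. For every Cartier divisor $M$ at infinity, the norm formula gives
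\[
\sum_w n_w\,w(M)=(f_*u)(f_*M)=f^*f_*Z_u\cdot M=\lambda^2u(M).
\]
Such divisors separate the points of $\VV$. So $u$ is the only $w$, and $n_u=\lambda^2$. In residue characteristic zero, $n_u$ is the product of the residue degree and the index $[\Lambda:\lambda\Lambda]$, where $\Lambda$ is the value group of $u$. If $u$ were infinitely singular, the residue degree would be $1$ and $\Lambda$ would embed in $\Q$, giving $n_u\le\lambda$. Hence $u$ is divisorial or irrational.

\smallskip
{\em Step 3: a divisorial point.} Suppose $u$ is irrational, so that it lies inside an edge of some $\Gamma_Y$. Near $u$, the map $f_*$ acts on the monomial weights of this edge by an integer matrix $A$. We have $Au=\lambda u$ and $|\det A|=[\Lambda:\lambda\Lambda]=\lambda^2$. Since $u$ is irrational, $A$ is not a nontrivial Jordan block, so $A^2=\lambda^2\,\mathrm{Id}$. On the edge, $Z_v^2$ is a quadratic form in the weights with rational coefficients. It is nonnegative at $u$, and cannot have a double root there unless it vanishes identically. So there are divisorial $v$ arbitrarily near $u$ with $Z_v^2\ge0$.

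In either case we have found a divisorial $v\in\TT$ with $V^2Z_v=Z_v$, hence with $U^2Z_v=Z_v$. If $Z_v+UZ_v$ has positive square, then Lemma \ref{big} gives (2). Otherwise $Z_v^2=0$ and $UZ_v=Z_v$, and Lemma \ref{iso} gives (1).
\end{proof}

\section{Higher dimension}\label{high}

Now $d$ is arbitrary and $\lambda:=\lambda_1>1$. Models and Cartier classes are defined as before. Recall that $\deg(f^n)\ge c\lambda^n$ for some $c>0$, by submultiplicativity.

\begin{proof}[Proof of Theorem \ref{highdim}]
Let $\alpha$ be a pointwise limit, as $s\to\lambda^+$, of the linear forms on Cartier classes
\[
M\longmapsto\sum_n s^{-n}\,(f^n)^*M\cdot H^{d-1}\Big/\sum_n s^{-n}\deg(f^n).
\]
It is nonnegative on effective classes, so it defines a movable curve class on each model. As in Lemma \ref{theta}, $\alpha(H)=1$, $\alpha\circ f^*=\lambda\alpha$, and $\alpha(K_Y)\le0$ for all $Y$.

Let $\Omega$ be the $\C(X)$-vector space of rational $1$-forms. A subspace $W$ defines a saturated subsheaf $W_Y\subset\Omega^1_Y$ on each model. The numbers $\alpha(c_1(W_Y))$ do not decrease as $Y$ gets higher; let $\deg W$ be their supremum. It is bounded above independently of $W$. Indeed $c_1(W_Y)=K_Y+c_1(W_Y^\perp)$, and $T_Y$ embeds in a fixed direct sum of copies of $\OO(mH)$. We have
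\[
\deg(f^*W)\ge\lambda\deg W,\qquad\deg(W+W')+\deg(W\cap W')\ge\deg W+\deg W'.
\]
The first inequality forces $\deg W\le0$ for all $W$. By the second, there is a largest subspace $W_0$ of degree $0$, and then $f^*W_0=W_0$.

There is a $c>0$ such that $\deg W\le-c$ for all $W\supsetneq W_0$. Otherwise, take a sequence $W_k\supsetneq W_0$ of the largest possible constant dimension with $\deg W_k\to0$. Then $\deg(W_k+W_l)\to0$. By maximality the sequence is eventually constant, which contradicts the choice of $W_0$. We consider three cases.

\smallskip
{\em Case 1: $W_0=0$.} On every model, all $\alpha$-slopes of $\Omega^1_Y$ are at most $-c/d$. By the tensor product theorem for movable classes \cite{GKP}, those of $\operatorname{Sym}^j\Omega^1_Y$ are at most $-jc/d$. Let $M$ be a big divisor on $Y$, and let $N=h^0(mM)$. Filter the trivial bundle $H^0(mM)\otimes\OO_Y$ by the order of vanishing at the variable point. The $j$th graded piece embeds in $\operatorname{Sym}^j\Omega_Y^1\otimes\OO(mM)$, so its rank $r_j$ is at most $\binom{j+d-1}{d-1}$. The degrees of the pieces sum to zero. Therefore
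\[
Nm\,\alpha(M)\ge\frac cd\sum_j jr_j\ge c'N^{1+1/d}
\]
for large $N$, where $c'>0$ depends only on $c$ and $d$. So $\vol(M)\le C\alpha(M)^d$, with $C$ independent of $Y$ and $M$. For $M=H+\lambda^{-n}(f^n)^*H$ we have $\alpha(M)=2$ and $\vol(M)\ge\lambda^{-n}\deg(f^n)$. Hence $\deg(f^n)\asymp\lambda^n$.

\smallskip
{\em Case 2: $0\ne W_0\ne\Omega$.} Choose $Y$ with $\alpha(c_1(W_{0,Y}))\ge-\varepsilon$, and let $\mathcal F\subset T_Y$ be the annihilator of $W_0$. Then $\mu_{\min}(\mathcal F)\ge(c-\varepsilon)/d$ and $\mu_{\max}(T_Y/\mathcal F)\le\varepsilon$. By \cite[Theorem 1.4]{CP}, in the form of \cite[Proposition 2.2]{Ou}, a saturated subsheaf with $\mu_{\min}(\mathcal F)>0$ and $2\mu_{\min}(\mathcal F)>\mu_{\max}(T_Y/\mathcal F)$ is an algebraically integrable foliation. This applies for small $\varepsilon$, and the leaves form an invariant fibration.

\smallskip
{\em Case 3: $W_0=\Omega$.} Then $\sup_Y\alpha(K_Y)=0$. Let $(Y,E)$ be as in the theorem, with $f^n$ ramified along $E$. Let $f^n$ lift to a morphism $Y'\to Y''$, where $Y'$ dominates $Y$ and $Y''$ contains the divisor $f^n(E)$. Then $E_{Y'}\le K_{Y'}-(f^n)^*K_{Y''}$, so $\alpha(E_{Y'})\le-\lambda^n\alpha(K_{Y''})$. The right side is arbitrarily small for high $Y''$. Since $E$ is smooth, $K_Y+E\le K_{Y'}+E_{Y'}$. We conclude that $\alpha(K_Y+E)\le0$.

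A pencil in a multiple of $K_Y+E$ thus gives a nonconstant rational function $\varphi$ with $\alpha(\varphi^*\OO_{\P^1}(1))=0$. The functions with this property form a subfield of $\C(X)$, which $f^*$ maps into itself. If its transcendence degree were $d$, some big class would have $\alpha$-degree zero, contradicting $\alpha(H)=1$. So its algebraic closure in $\C(X)$ defines an invariant fibration.
\end{proof}

\section{Degree growth data}\label{data}

Table \ref{tab} shows that each case of Theorem \ref{main} and each exponent of Theorem \ref{degthm} occurs for a resonant map of a rational surface. In the third row, $E=\C/\Z[i]$ and $i$ acts diagonally.

\begin{table}[h]
\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
Map & $\lambda_2$ & $\deg(f^n)$ & Case\\
\hline
$(z^2,w^2)$ & $4$ & $2^n$ & (1), (2)\\
$(z^2,zw^2)$ & $4$ & $n\,2^n$ & (1), genus $0$\\
$(2x,\,x+2y)$ on $(E\times E)/\langle i\rangle$ & $16$ & $n^2\,4^n$ & (1), genus $1$; (2)\\
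$(z^2w^{-1},zw^2)$ & $5$ & $5^{n/2}$ & (3)\\
\hline
\end{tabular}
\end{center}
\caption{\label{tab}Resonant maps and the order of growth of their degrees.}
\end{table}

\begin{question}
Let $d\ge3$ and $\lambda_d=\lambda_1^d>1$, and suppose that no iterate of $f$ preserves a fibration. Is $f$ birationally conjugate to a holomorphic self-map of a normal projective variety, or to a finite quotient of a monomial map?
\end{question}

\end{document}
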